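\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\en}{\mathfrak{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pP}{\psi_{\rm P}}
\newcommand{\fP}{\phi_{\rm P}}
\newcommand{\eP}{e_{\rm P}}
\newcommand{\cP}{c_{\rm P}}
\newcommand{\HP}{H_{\rm P}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\ran}{Ran}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Vibrations of a strongly coupled polaron]{Exponentially long-lived and stable vibrations\\ of a strongly coupled polaron}
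\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Landau--Pekar equations predict that a strongly coupled polaron can vibrate without damping. In Fr\"ohlich's quantum model, a vibration carrying more than one phonon energy lies in the continuum and may decay. We prove that every isolated vibrational level, however high, survives for a time $\exp(\alpha^{1-\epsilon})$, where $\alpha$ is the coupling constant, and we approximate the dynamics in norm on this time scale. We also prove that some levels never decay: the Fr\"ohlich Hamiltonian has mass shells embedded in the continuum, and their number tends to infinity with $\alpha$.
\end{abstract}

\maketitle

\section{Introduction and Main result}

\subsection{Setting of the problem}

An electron in an ionic crystal polarizes its surroundings, and at strong coupling it is trapped by this polarization. Landau and Pekar \cite{LP} described the resulting polaron by a classical field equation. Frank and Gang \cite{FG} derived this equation from Fr\"ohlich's quantum model for times $t\ll\alpha$ and asked about longer times. We study the long-time question for small vibrations of the polaron. Does a vibrating polaron relax by emitting phonons, and how soon?

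We use the units of \cite{FG}, with $k$ replaced by $-k$, and write $h=\alpha^{-2}$. Let $\F$ be the bosonic Fock space over $L^2(\R^3)$, with $[b_k,b_{k'}^*]=h\delta(k-k')$. The Hamiltonian is the semibounded form on $\mathcal H=L^2(\R^3)\otimes\F$ given by
$$
H=p^2+N+V,\qquad N=\int b_k^*b_k\,dk,\qquad V=\int\left(e^{ik\cdot x}b_k+e^{-ik\cdot x}b_k^*\right)\frac{dk}{|k|},
$$
where $p=-i\nabla_x$. It commutes with the total momentum $p+P_f$, where $P_f=h^{-1}\int k\,b_k^*b_k\,dk$. Writing $\Psi(x)=(2\pi)^{-3/2}\int e^{i(P-P_f)\cdot x}\Psi(P)\,dP$ decomposes $H$ into operators $H(P)$ on $\F$, in which $p=P-P_f$ and $x=0$. With $E_0=\inf\sigma(H)$ one has \cite{Mo,LMM}
\begin{equation}\label{eq:ess}
\sigma_{\rm ess}(H(P))=[E_0+h,\infty)\qquad\text{for all }P .
\end{equation}

The energy of the Landau--Pekar equations is
$$
\mathcal E(\psi,\phi)=\langle\psi,(p^2+V_\phi)\psi\rangle+\|\phi\|^2,\qquad V_\phi(x)=2\re\int e^{ik\cdot x}\phi(k)\frac{dk}{|k|},
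$$
with $\|\psi\|=1$. Its minimum $\eP<0$ is attained at a radial pair $(\pP,\fP)$, which is unique up to translations and a phase \cite{Li}. The Landau--Pekar mass is $\alpha^4m$, where $m=\frac23\|k\fP\|^2$.

We call $f\in L^2(\R^3)$ \emph{real} if $f(-k)=\overline{f(k)}$. Let $\HP\geq0$ be $p^2+V_{\fP}$ minus its lowest eigenvalue, and let $q=1-|\pP\rangle\langle\pP|$. Define $T$ by
$$
\langle f,Tf\rangle=\langle qV_f\pP,\HP^{-1}qV_f\pP\rangle\qquad\text{for real }f .
$$
Then $1-T$ is the Hessian of the energy with respect to the field. The operator $T$ is of trace class, $0\le T\le1$, and $\ker(1-T)$ is spanned by the translation modes $-ik_j\fP$ \cite[Lemma 1.1]{MMS}. Moreover, $T$ commutes with $O(3)$. It is injective, since $qV_f\pP=0$ forces $V_f$ to be constant. Hence the non-zero eigenvalues $\omega_j$ of $\sqrt{1-T}$ lie in $(0,1)$ and converge to $1$, and there are infinitely many of them in each angular momentum sector. The numbers $h\omega_j$ are the frequencies of the small vibrations of the classical polaron when the electron follows the field adiabatically.

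For real $f$ the operators $X(f)=\frac12(b(f)+b^*(f))$ commute. We write $\langle X,TX\rangle=\sum_j t_jX(e_j)^2$, where $t_j,e_j$ are the eigenvalues and real eigenfunctions of $T$. Splitting off the translation modes gives
$$
\F=L^2(\R^3,d\xi)\otimes\F_\perp,\qquad \xi=\frac{2\alpha}{m}X(-ik\fP),
$$
and
\begin{equation}\label{eq:bog}
h^{-1}\big(N-\langle X,TX\rangle\big)=-\frac{\Delta_\xi}{2m}+\B+E_B,\qquad E_B=\tfrac12\tr\big(\sqrt{1-T}-1\big).
\end{equation}
Here $\B$ acts in $\F_\perp$ and describes independent oscillators with frequencies $\omega_j$. Its eigenvalues are the finite sums $\sum_jn_j\omega_j$ with integers $n_j\ge0$. When expressed through the canonical operators $\alpha b_k$, none of these objects depends on $\alpha$.

Since $\omega_j\to1$, the spectrum of $\B$ is countable and
\begin{equation}\label{eq:essB}
\sigma_{\rm ess}(\B)=1+\sigma(\B).
\end{equation}
Its isolated points are eigenvalues of finite multiplicity, and they are dense in $\sigma(\B)$. We call them \emph{isolated levels}. There are isolated levels of arbitrarily high energy. We write $\mathcal V_\lambda$ for the eigenspace of such a level and $p_\lambda$ for the projection onto it.

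\subsection{Main result}

By \eqref{eq:ess}, a level $\lambda>1$ lies in the continuum of every $H(P)$. The couplings between the oscillators are powers of $\alpha^{-1}$, so one might expect a lifetime that is a power of $\alpha$. It is in fact much longer.

\begin{theorem}\label{thm:life}
Let $\lambda$ be an isolated level and let $A,\epsilon>0$. For all large $\alpha$ and all $|P|\le A\alpha$ there are an isometry $J_\lambda(P):\mathcal V_\lambda\to\F$ and a self-adjoint operator $\E_\lambda(P)$ on $\mathcal V_\lambda$, both measurable in $P$, such that
\begin{equation}\label{eq:life}
\big\|H(P)J_\lambda(P)-J_\lambda(P)\E_\lambda(P)\big\|\le\exp(-\alpha^{1-\epsilon})
\end{equation}
and, uniformly in $P$,
\begin{equation}\label{eq:disp}
\E_\lambda(P)=E_0+\frac{\lambda}{\alpha^2}+\frac{|P|^2}{2m\alpha^4}+o(\alpha^{-2}).
\end{equation}
\end{theorem}

This gives an effective evolution for explicit initial data. Put $W(f)=e^{b^*(f)-b(f)}$ and $W=W(\alpha^2\fP)$, and consider
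\begin{equation}\label{eq:data}
\Psi_0=\pP\otimes W(\eta_0\otimes\eta),\qquad\eta_0\in L^2(\R^3),\quad\eta\in\F_\perp,
\end{equation}
with $\eta_0,\eta$ normalized and independent of $\alpha$. This class contains the product states $\pP\otimes W(\alpha^2\phi_0)\Omega$ of \cite{FG} with $\phi_0=\fP+\alpha^{-1}f$, for any $f\in L^2(\R^3)$.

\begin{theorem}\label{thm:dyn}
Let $\mathcal L$ be a finite set of isolated levels and let $A,\epsilon>0$. Take $J_\lambda$ and $\E_\lambda$ as constructed for Theorem \ref{thm:life} with $\epsilon/2$, and define
$$
\Psi_t^{\rm eff}(P)=\one(|P|\le A\alpha)\,\alpha^{-3/2}\,\widehat{\eta_0}(P/\alpha)\sum_{\lambda\in\mathcal L}J_\lambda(P)e^{-it\E_\lambda(P)}p_\lambda\eta .
$$
Then
$$
\limsup_{\alpha\to\infty}\ \sup_{|t|\le\exp(\alpha^{1-\epsilon})}\big\|e^{-itH}\Psi_0-\Psi^{\rm eff}_t\big\|\le\big\|\one(|\nabla_\xi|>A)\eta_0\big\|+\Big\|\eta-\sum_{\lambda\in\mathcal L}p_\lambda\eta\Big\| .
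$$
\end{theorem}

The right side can be made arbitrarily small whenever $\eta$ lies in the closed span of the isolated levels. The polaron then keeps its vibrational quanta for exponentially long times. The only vectors not covered come from eigenvalues of $\B$ that lie in $\sigma_{\rm ess}(\B)$. Such an eigenvalue requires an exact relation $\sum_jn_j\omega_j\in\{1,2,\dots\}$ with integers $n_j$. If no such relation holds, the theorem covers all states \eqref{eq:data}.

Our last result says that some levels in the continuum do not decay at all. By rotation invariance we may take $P$ parallel to the third axis. Let $O(2)$ be the group of orthogonal maps fixing this axis pointwise. We call a vector in $\F$ or $\F_\perp$ \emph{pseudoscalar} if each $\varrho\in O(2)$ acts on it as multiplication by $\det\varrho$. Let $\omega_*$ be the smallest $\omega_j$ whose mode has non-zero angular momentum.

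\begin{theorem}\label{thm:emb}
Let $\lambda$ be an isolated level, let $r$ be the dimension of the pseudoscalar subspace of $\mathcal V_\lambda$, and suppose that $\lambda+A^2/2m<1+\omega_*$. Then, for all large $\alpha$ and all $|P|\le A\alpha$, the operator $H(P)$ has at least $r$ eigenvalues, counted with multiplicity, of the form \eqref{eq:disp}. There are infinitely many isolated levels in $(1,1+\omega_*)$ with $r\ge1$.

In particular, for every $n$ there are $A,\alpha_0>0$ such that $H(P)$ has at least $n$ eigenvalues in the interior of its essential spectrum whenever $\alpha\geq\alpha_0$ and $|P|\le A\alpha$.
\end{theorem}

These eigenvalues exist on an open set of momenta. They therefore describe stable particles, and wave packets built from them never radiate.

The mechanism behind Theorem \ref{thm:life} is the following. A free phonon has energy exactly $h$. When an isolated level decays, an energy mismatch of order $h$ must therefore be taken up by recoil. The polaron is so heavy that this requires a momentum of order $\alpha$, and its smooth polarization cloud absorbs such a momentum only with exponentially small amplitude. Theorem \ref{thm:emb} rests on a selection rule: a pseudoscalar state can emit a phonon only if the remaining polaron is still excited.

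We leave three questions open. We do not decide whether an exact relation among the $\omega_j$ exists. We do not prove that the levels not covered by Theorem \ref{thm:emb} eventually decay. Finally, we do not treat vibrations whose amplitude is of order one instead of $\alpha^{-1}$.

\subsection{Comparison with earlier results}

The strong coupling dynamics was first studied in \cite{FS,FG}. Times $t\ll\alpha^2$ were reached in \cite{Gr,LRSS}. Norm approximations for times of order $\alpha^2$, which involve the quadratic operator \eqref{eq:bog}, were proved in \cite{Mi1,LMRSS}. These works cover a bounded number of periods of the vibration, and \cite{LMRSS} allows amplitudes of order one. Theorem \ref{thm:dyn} concerns small amplitudes and covers exponentially many periods.

Below the threshold $E_0+h$ much is known. The ground state energy and the energy-momentum relation were determined to order $h$ in \cite{MMS,BS1,BS2}, and the effective mass in \cite{BS2,Br}. Mitrouskas and Seiringer \cite{MS} proved that excited bound states exist. Mitrouskas \cite{Mi2} recently showed that at $P=0$ their energies are $E_0+h\lambda+o(h)$, where $\lambda$ runs through the levels below $1$. This is the closest earlier work. These results use variational principles, which do not locate states inside the continuum. The spectral and scattering theory of \cite{MR,DM} reaches into the continuum and allows for embedded mass shells. To our knowledge, it was not known whether the Fr\"ohlich model has any.

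Several of our tools have known precursors. Lemma \ref{lem:V} is a form of the Lieb--Yamazaki estimate \cite{LY}, and Appendix \ref{app} adapts the argument of Lieb and Thomas \cite{LT}. Completing the square in the electron variable, localizing the center of the phonon cloud, and lifting fiber states to $\mathcal H$ appear in \cite{FrSe,BS1,BS2,Mi2}. Our lift uses the field amplitude instead of the phonon positions, and it intertwines the operators instead of only comparing their energies. The exponential bound is a Combes--Thomas estimate \cite{CT} in the net momentum of the fast particles. The selection rule is analogous to that for atomic states of unnatural parity \cite{GP}. Compactness from a pull-through formula is used as in \cite{GLL}.

\section{Outline of the proof}

\subsection{Notation and known results}

We fix $\kappa\in(0,1/20)$ and put $\Lambda=R=\alpha^\kappa$. We use $\Lambda$ as a momentum and $R$ as a length. We write $u=P/\alpha$ and $\langle p\rangle=(1+p^2)^{1/2}$. Constants in $\lesssim$ are independent of $\alpha$, and $o(\cdot)$ refers to $\alpha\to\infty$, uniformly for $|P|\le A\alpha$. On $\mathcal H$, and in each fiber, we set
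$$
\en(\Psi)^2=\langle\Psi,(H-E_0+h)\Psi\rangle .
$$
Lemma \ref{lem:V} below implies $p^2+N+1\lesssim H-E_0+1$.

We use the following known results, whose normalizations differ from ours by a scaling. First, by \cite{MMS,BS1,BS2}, uniformly in $P\in\R^3$,
\begin{equation}\label{eq:known}
E_0=\eP+hE_B+o(h),\qquad H(P)\ge E_0+h\min\{|u|^2/2m,\,1\}-o(h).
\end{equation}
Second, $\pP$ decays exponentially and $\langle k\rangle^n\fP\in L^2$ for all $n$; see \cite{Li,MMS}. Third, let $\pP^z=\pP(\cdot-z)$ and $\fP^z=e^{-ik\cdot z}\fP$. By \cite[Lemma 2.6]{FRS}, which rests on \cite{Li,Le},
$$
\inf_\phi\mathcal E(\psi,\phi)-\eP\gtrsim\inf_{z,\vartheta}\|\psi-e^{i\vartheta}\pP^z\|_{H^1}^2 .
$$
We have $\mathcal E(\psi,\phi)=\inf_{\phi'}\mathcal E(\psi,\phi')+\|\phi+\sigma_\psi\|^2$ with $\sigma_\psi=|k|^{-1}\int|\psi|^2e^{-ik\cdot x}dx$. By the Hardy--Littlewood--Sobolev inequality, $\psi\mapsto\sigma_\psi$ is Lipschitz from normalized functions in $H^1$ to $L^2$. Therefore
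\begin{equation}\label{eq:coer}
\mathcal E(\psi,\phi)-\eP\gtrsim\inf_{z,\vartheta}\big(\|\psi-e^{i\vartheta}\pP^z\|^2+\|\phi-\fP^z\|^2\big).
\end{equation}

\subsection{Decomposition of the Hamiltonian}

In the momentum representation, $V$ has a non-negative kernel. It describes \emph{transitions} in which one phonon of momentum $k$ is emitted or absorbed, while the electron momentum changes from $p$ to $p'=p\mp k$. If $\mu$ is a bounded function of the initial and final configurations, then $V[\mu]$ denotes the form whose kernel is that of $V$ multiplied by $\mu$. A transition is \emph{hard} if $\max\{|p|,|p'|,|k|\}>\Lambda$.

\begin{proposition}\label{prop:hard}
If $|\mu|\le1$ and $\mu$ is supported on hard transitions, then, on $\mathcal H$ and in every fiber,
$$
|\langle\Phi,V[\mu]\Psi\rangle|\lesssim\Lambda^{-1/2}\en(\Phi)\en(\Psi).
$$
\end{proposition}

Let $H^0$ be $H$ with the hard transitions removed. By the proposition, the form of $H^0-E_0+h$ equals $(1+o(1))\en^2$. The operator $H^0(P)$ leaves invariant the \emph{soft subspace}, on which the electron and all phonons have momenta of size at most $\Lambda$. We denote its restriction to this subspace by $S(P)$. Then $S(P)\geq E_0$. We put
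$$
\widehat S(P)=h^{-1}(S(P)-E_0)-|u|^2/2m .
$$

\begin{proposition}\label{prop:soft}
Let $|P|\le A\alpha$.

{\rm(a)} If $s_\alpha\in\sigma(\widehat S(P))$ is bounded, then $\dist(s_\alpha,\sigma(\B))\to0$. On vectors that are odd under a reflection fixing $P$, one has $\widehat S(P)\ge\omega_*-o(1)$.

{\rm(b)} Let $\lambda$ be an isolated level, and let $\Pi^0$ be the spectral projection of $\widehat S(P)$ for a small fixed interval around $\lambda$. For large $\alpha$ there is a unitary map $I_0(P):\mathcal V_\lambda\to\ran\Pi^0$. It is measurable in $P$ and commutes with the orthogonal maps fixing $P$.

{\rm(c)} Let $\eta\in\mathcal V_\lambda$, and let $\eta_0\in L^2(\R^3)$ have Fourier transform supported in $|u|\le A$. Then the vector with fibers $\alpha^{-3/2}\widehat{\eta_0}(u)I_0(P)\eta$ differs in norm from $\pP\otimes W(\eta_0\otimes\eta)$ by $o(1)$.
\end{proposition}

Let $E_{\rm odd}$ be the infimum, over all $P'\in\R^3$ and all reflections fixing $P'$, of the spectrum of $H(P')$ on the vectors that are odd under the reflection.

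\begin{proposition}\label{prop:hvz}
On the pseudoscalar subspace, the spectrum of $H(P)$ below $E_{\rm odd}+h$ is discrete.
\end{proposition}

\subsection{Reduction of the proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:life}]
Choose $\kappa<\epsilon/2$ and put $E_\lambda=E_0+h(\lambda+|u|^2/2m)$. In the fiber $P$, consider the multiplication operator
$$
Q=p\,\one(|p|>\Lambda)+\sum_jk_j\one(|k_j|>\Lambda).
$$
Then $P-Q$ is the sum of all momenta of size at most $\Lambda$. Hence only hard transitions change $Q$, and they change it by at most $3\Lambda$. Let $\mathcal K=\ran\one(|Q|\le\alpha^{1-\kappa})$. This subspace is invariant under $H^0(P)$.

We first locate the spectrum of $H^0(P)$ on $\mathcal K$. Where $|p|>\Lambda$, we have $H^0(P)\ge\Lambda^2$. Where $|p|\le\Lambda$ and there are $n\ge1$ phonons with $|k|>\Lambda$, the operator is a direct integral of the operators $S(P-Q)+nh$. Since $|Q|=o(\alpha)$, Proposition \ref{prop:soft}(a) shows that its spectrum at distance $O(h)$ from $E_0$ lies within $o(h)$ of
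$$
E_0+h\big(|u|^2/2m+n+\sigma(\B)\big).
$$
By \eqref{eq:essB}, this set has distance $\gtrsim h$ from $E_\lambda$. What remains is the soft subspace. Thus, for every small fixed $\gamma>0$, the circle $|z-E_\lambda|=\gamma h$ has distance $\gtrsim h$ from the spectrum of $H^0(P)$ on $\mathcal K$, and its Riesz projection is $\Pi^0$. With $G=H^0(P)-E_0+h$ we have on this circle
\begin{equation}\label{eq:res}
\big\|G^{1/2}(H^0(P)-z)^{-1}G^{1/2}\big\|_{\mathcal K}\lesssim1 .
\end{equation}

Let $\widetilde H$ be the restriction of the form of $H(P)$ to $\mathcal K$, and let $w=e^{|Q|/\Lambda}$, which is bounded on $\mathcal K$. Both $\widetilde H$ and $w\widetilde Hw^{-1}$ have the form $H^0(P)+V[\mu]$, where $|\mu|\le e^3$ and $\mu$ is supported on hard transitions. By Proposition \ref{prop:hard} and \eqref{eq:res}, the Neumann series for their resolvents converge on the circle. Hence the Riesz projection $\Pi$ of $\widetilde H$ satisfies
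$$
\|\Pi-\Pi^0\|=o(1),\qquad\|G^{1/2}w\Pi w^{-1}\|\lesssim h^{1/2}.
$$
Since $\gamma$ can be taken arbitrarily small, also $\|(\widetilde H-E_\lambda)\Pi\|=o(h)$.

The map $\Pi:\ran\Pi^0\to\ran\Pi$ has a bounded inverse, and $w=1$ on $\ran\Pi^0$. It follows that $\|G^{1/2}w\Pi\|\lesssim h^{1/2}$. For $\Psi\in\ran\Pi$, the difference $H(P)\Psi-\widetilde H\Psi$ comes from transitions that leave $\mathcal K$. These start where $|Q|\ge\alpha^{1-\kappa}-3\Lambda$. As $G$ commutes with $Q$, Proposition \ref{prop:hard} gives
\begin{equation}\label{eq:leak}
\big|\langle\Phi,H(P)\Psi\rangle-\langle\Phi,\widetilde H\Psi\rangle\big|\lesssim h^{1/2}\beta\,\en(\Phi)\|\Psi\|,\qquad\beta=\exp(-\alpha^{1-2\kappa}).
\end{equation}

It remains to pass from forms to operators. Let $\chi=\one(|H(P)-E_\lambda|\le h)$. By \eqref{eq:leak},
$$
\|H(P)\chi\Pi-\chi\widetilde H\Pi\|\lesssim h\beta .
$$
Testing \eqref{eq:leak} with vectors in the range of $(1-\chi)(H(P)-E_\lambda)^{-1}$ gives
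$$
\|(1-\chi)\Pi\|\le o(1)\|(1-\chi)\Pi\|+C\beta ,
$$
so $\|(1-\chi)\Pi\|\lesssim\beta$. Let $I$ be the isometric factor in the polar decomposition of $\Pi I_0(P)$. Let $J_\lambda(P)$ be the isometric factor of $\chi I$, and put $\E_\lambda(P)=I^*\widetilde HI$. Since $I^*\chi I=1+O(\beta)$, these operators satisfy \eqref{eq:life} and \eqref{eq:disp}. We note that $J_\lambda(P)=I_0(P)+o(1)$, and that $J_\lambda(P)$ commutes with the orthogonal maps fixing $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dyn}]
At $t=0$ the claim follows from $J_\lambda=I_0+o(1)$ and Proposition \ref{prop:soft}(c). By Duhamel's formula and \eqref{eq:life},
$$
\|e^{-itH}\Psi_0^{\rm eff}-\Psi_t^{\rm eff}\|\lesssim|t|\exp(-\alpha^{1-\epsilon/2}).
$$
This tends to zero on the stated time interval.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:emb}]
We claim that
\begin{equation}\label{eq:odd}
E_{\rm odd}\ge E_0+h\omega_*-o(h).
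\end{equation}
For $|P'|^2\ge2m\alpha^2$ the required bound follows from \eqref{eq:known}, since $\omega_*<1$. For smaller $P'$, Proposition \ref{prop:hard} allows us to replace $H(P')$ by $H^0(P')$. On the orthogonal complement of the soft subspace, $H^0(P')\ge E_0+h$. On the soft subspace we use Proposition \ref{prop:soft}(a). This proves \eqref{eq:odd}.

The isometry $J_\lambda(P)$ maps the pseudoscalar subspace of $\mathcal V_\lambda$ to an $r$-dimensional pseudoscalar subspace of $\F$. On that subspace $\|H(P)-E_\lambda\|=o(h)$. By the spectral theorem, the pseudoscalar spectral subspace of $H(P)$ for an interval of length $o(h)$ around $E_\lambda$ has dimension at least $r$. By \eqref{eq:odd} and the hypothesis, this interval lies below $E_{\rm odd}+h$. Proposition \ref{prop:hvz} shows that the spectrum there consists of eigenvalues.

We now exhibit the levels. Every eigenspace of $T$ with non-zero angular momentum contains two orthonormal modes that transform under $O(2)$ like $(x_1,x_2)$. Let $a_1^*,a_2^*$ create quanta of $\B$ in such modes with frequency $\omega_*$. Let $\tilde a_1^*,\tilde a_2^*$ do the same for angular momentum one and a frequency $\omega_j>\omega_*$. Applying $a_1^*\tilde a_2^*-a_2^*\tilde a_1^*$ to the ground state of $\B$ gives a pseudoscalar eigenvector with eigenvalue $\omega_*+\omega_j$. These eigenvalues increase to $1+\omega_*$. By \eqref{eq:essB}, the set $\sigma_{\rm ess}(\B)\cap[0,1+\omega_*]$ is finite, because $\sigma(\B)$ is discrete below $1$. So all but finitely many of them are isolated and larger than $1$. The last assertion now follows from \eqref{eq:ess}.
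\end{proof}

We prove Proposition \ref{prop:hard} in Section \ref{sec:hard}, Proposition \ref{prop:soft} in Sections \ref{sec:conc} and \ref{sec:soft}, and Proposition \ref{prop:hvz} in Section \ref{sec:hvz}.

\section{Bound on the hard transitions}\label{sec:hard}

For $r\geq1$ put
$$
N_{>r}=\int_{|k|>r}b_k^*b_k\,dk,\qquad Y_r=(p^2+N)\one(|p|>r)+N_{>r}.
$$

\begin{lemma}\label{lem:V}
Let $|\mu|\le1$. On $\mathcal H$ and in every fiber,
\begin{align}
|\langle\Phi,V[\mu]\Psi\rangle|&\lesssim\|\langle p\rangle\Phi\|\,\|(N+h)^{1/2}\Psi\|+\|(N+h)^{1/2}\Phi\|\,\|\langle p\rangle\Psi\|,\label{eq:V1}\\
|\langle\Phi,V[\mu]\Psi\rangle|&\lesssim\|\langle p\rangle(N+h)^{1/2}\Phi\|\,\|\langle p\rangle\Psi\| .\label{eq:V2}
\end{align}
If $\mu$ is supported in $|k|>r$, then \eqref{eq:V1} holds with an extra factor $r^{-1/2}$. If $\mu$ is supported where $\max\{|p|,|p'|\}>r$, then
\begin{equation}\label{eq:V3}
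|\langle\Phi,V[\mu]\Psi\rangle|\lesssim r^{-1/2}\|(Y_{r/2}+h)^{1/2}\Phi\|\,\|(Y_{r/2}+h)^{1/2}\Psi\| .
\end{equation}
\end{lemma}

\begin{proof}
We may replace $\Phi$, $\Psi$ and $\mu$ by their absolute values in the momentum representation. Let $p_+$ be the larger of the two electron momenta. Then $|k|\le2|p_+|$, so
$$
|k|^{-1}\le\langle p_+\rangle f(k),\qquad f(k)=|k|^{-1}\langle k/2\rangle^{-1}\in L^2 .
$$
Split the form according to whether $p_+$ belongs to $\Phi$ or to $\Psi$, and put the factor $\langle p_+\rangle$ on that vector. What remains is a field operator with coupling function $f$. It is bounded by $2\|f\|$ times one factor $(N+h)^{1/2}$, which may be put on either side. Here $N$ only needs to count the phonons in the support of $f$. This gives \eqref{eq:V1} and \eqref{eq:V2}. The improvement follows from $\|f\one(|k|>r)\|\lesssim r^{-1/2}$.

For \eqref{eq:V3} we use $|k|^{-1}\le|p_+|f(k)$ with $f=|k|^{-1}\max\{r,|k|/2\}^{-1}$. Again $\|f\|\lesssim r^{-1/2}$. The vector carrying $p_+$ contributes the norm of $|p|\one(|p|>r)$ applied to it. On the other vector, the part $|k|>r/2$ needs only $N_{>r/2}+h$. In the part $|k|\le r/2$ that vector has electron momentum larger than $r/2$, so $N\one(|p|>r/2)+h$ suffices.
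\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hard}]
Let $H^{(r)}$ be $H$ without the transitions for which $\max\{|p|,|p'|,|k|\}>r$. These transitions have $\max\{|p|,|p'|\}>r/2$. So \eqref{eq:V3} gives
$$
H^{(r)}\le H+Cr^{-1/2}(Y_{r/4}+h).
$$
The operator $H^{(r)}$ commutes with $\one(|p|>r)$ and does not act on the phonons with $|k|>r$, except through $N_{>r}$. On $|p|>r$ it equals $p^2+N$. On states with $|p|\le r$ and $N_{>r}=0$ its expectation equals that of $H$. Hence $H^{(r)}\ge E_0+N_{>r}$ on $|p|\le r$. Since $E_0\le0$, we obtain $H^{(r)}-E_0\ge Y_r/2$, and so
$$
Y_r\le2(H-E_0)+Cr^{-1/2}(Y_{r/4}+h).
$$
We iterate this $n$ times starting from $r=\Lambda/4$, with $n$ fixed and $\Lambda^{-n/2}\le h$. In the last step we use $Y_r\lesssim H-E_0+1$. The result is
$$
Y_{\Lambda/4}\lesssim H-E_0+h .
$$
This holds on $\mathcal H$, and hence in almost every fiber. It extends to every fiber by Fatou's lemma, since the form of $H(P)$ is continuous in $P$. Now apply \eqref{eq:V3} with $r=\Lambda/2$.
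\end{proof}

\section{Concentration of the field}\label{sec:conc}

\subsection{Functions of the field}

We represent $\F$ as an $L^2$ space in which all $X(f)$ with real $f$ are multiplication operators. Then
$$
c(y)=X(\fP^y)
$$
is a smooth random function of $y\in\R^3$. Its classical analogue is $c_\phi(y)=\langle\fP^y,\phi\rangle$ for real $\phi$, and $\|c_\phi\|_{C^2(\R^3)}\lesssim\|\phi\|$. The function $\cP=c_{\fP}$ has a strict global maximum at $0$, tends to $0$ at infinity, and satisfies $\nabla^2\cP(0)=-m/2$.

Let $F(x,c)$ be real, bounded, and Lipschitz in $x$ and in the $C^2$ norm of $c$ on bounded sets. Then $F$ has a bounded derivative $\D F\in L^2(dk)$ with respect to the field \cite[Section 5.11]{Bo}. It preserves the form domain of $H$, it commutes with $V$, and
$$
b(F\Psi)=Fb\Psi+\tfrac h2(\D F)\Psi ,
$$
where $b\Psi$ denotes the function $k\mapsto b_k\Psi$. Consequently,
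\begin{align}
\langle\Phi,HF\Psi\rangle-\langle F\Phi,H\Psi\rangle={}&\langle\nabla\Phi,(\nabla F)\Psi\rangle-\langle(\nabla F)\Phi,\nabla\Psi\rangle\notag\\
&+\tfrac h2\big(\langle b\Phi,(\D F)\Psi\rangle-\langle(\D F)\Phi,b\Psi\rangle\big).\label{eq:comm}
\end{align}
Put $\Gamma(F)=|\nabla_xF|^2+\frac{h^2}4\|\D F\|^2$. For a family $F_z$ with $\int F_z^2\,dz\lesssim1$ we have
\begin{equation}\label{eq:ims}
\int\en(F_z\Psi)^2\,dz\lesssim\en(\Psi)^2+\int\langle\Psi,\Gamma(F_z)\Psi\rangle\,dz .
\end{equation}
Indeed, adjoin the function $(C-\int F_z^2dz)^{1/2}$ with $C$ large, apply the IMS formula, and drop the additional non-negative term. The same bound holds for a single function $F$.

We also use locality: $\nabla\Phi$ and $b\Phi$ vanish almost everywhere on $\{\Phi=0\}$. Hence the forms of $H$ and of $\int f(k)b_k^*b_k\,dk$, for bounded $f$, vanish between vectors with disjoint supports.

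\subsection{Distance to the minimizers}

Write $|f|_2=|f|+|\nabla f|+|\nabla^2f|$ and define
$$
d_z=\frac{|x-z|}R+\sup_y\Big(\min\big\{1,\,|c-\cP(\cdot-z)|_2(y)\big\}-\big(\tfrac{|y-z|}R-3\big)_+\Big),
$$
and $d=\min\{1,\inf_zd_z\}$. These functions are $R^{-1}$-Lipschitz in $x$ and uniformly Lipschitz in $c$. Moreover, $d_z$ is uniformly Lipschitz in $z$.

\begin{lemma}\label{lem:bad}
For every fixed $\epsilon>0$,
$$
\|\one(d>\epsilon)\Psi\|+\|\one(d>\epsilon)\nabla\Psi\|+\|\one(d>\epsilon)b\Psi\|\lesssim\en(\Psi).
$$
\end{lemma}

\begin{proof}
For every $z$ we have $d(x,c_\phi)\le\min\{1,|x-z|/R\}+C\|\phi-\fP^z\|$. So \eqref{eq:coer} gives
$$
\int|\psi(x)|^2d(x,c_\phi)^2\,dx\lesssim\mathcal E(\psi,\phi)-\eP+R^{-2}.
$$
By Lemma \ref{lem:semi} and \eqref{eq:known}, $d^2\lesssim H-E_0+o(1)$.

Let $F$ be a smooth function of $d$ that equals $1$ for $d\geq\epsilon$ and $0$ for $d\le\epsilon/2$. The last bound gives $\|F\Psi\|\lesssim\en(F\Psi)$. With \eqref{eq:ims} we find
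$$
\langle F\Psi,(p^2+N+1)F\Psi\rangle\lesssim\en(F\Psi)^2\lesssim\en(\Psi)^2+R^{-2}\|\one(d>\epsilon/2)\Psi\|^2 .
$$
Iterate this $n$ times, with $n$ fixed and $R^{-2n}\le h$.
\end{proof}

\subsection{Coercivity at a fixed center}

Let $\ell$ be smooth, with $\ell(t)=0$ for $|t|\le\delta_0$ and $\ell(t)=t$ for $|t|\ge2\delta_0$. Put
$$
U(c)=|\nabla c(0)|^2+\ell\big(c(0)-\cP(0)\big)^2 .
$$
We fix $\delta_0$ so small that $U(\cP(\cdot-z))\gtrsim\min\{|z|^2,1\}$. Since $U(c_\phi)^{1/2}$ is Lipschitz in $\phi$, \eqref{eq:coer} implies
\begin{equation}\label{eq:coerU}
\|\phi-\fP\|^2\lesssim\mathcal E(\psi,\phi)-\eP+U(c_\phi)\qquad\text{for real }\phi .
\end{equation}
Since $W^*b_kW=b_k+\fP(k)$, we have
$$
\widehat H:=W^*HW-\eP=\HP+N+V-\overline V,\qquad\overline V=\langle\pP,V\pP\rangle=-2X(\fP).
$$
We write $\Phi=\pP\otimes\Upsilon+\Phi^\perp$ with $\Phi^\perp=q\Phi$.

\begin{lemma}\label{lem:local}
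$\|N^{1/2}\Phi\|^2+\|\langle p\rangle\Phi^\perp\|^2\lesssim\en(W\Phi)^2+\langle W\Phi,U(c)W\Phi\rangle$.
\end{lemma}

\begin{proof}
Put $\widehat U=W^*U(c)W$. By \eqref{eq:known} it suffices to bound the left side by a constant times $\langle\Phi,(\widehat H+\widehat U+Ch)\Phi\rangle$.

Suppose first that $\Phi$ is supported where $N\le2\rho$. We have
$$
\langle\Phi,\widehat H\Phi\rangle=\langle\Upsilon,N\Upsilon\rangle+\langle\Phi^\perp,(\HP+N+V-\overline V)\Phi^\perp\rangle+2\re\langle\Phi^\perp,V\pP\otimes\Upsilon\rangle .
$$
On $\ran q$, $\HP$ is comparable to $\langle p\rangle^2$. Given $\epsilon>0$, \eqref{eq:V1} therefore allows us to fix $\rho$ so small that $V-\overline V\geq-\epsilon\HP$ in the middle term. Completing the square gives
$$
\langle\Phi,\widehat H\Phi\rangle\ge\big\langle\Upsilon,\big(N-(1-2\epsilon)^{-1}\langle X,TX\rangle\big)\Upsilon\big\rangle+\langle\Phi^\perp,(\epsilon\HP+N)\Phi^\perp\rangle .
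$$
Moreover, $\widehat U\ge\frac m2\langle X,T_0X\rangle$, where $T_0$ projects onto the translation modes. For small $\epsilon$, the trace class operator $T'=(1-2\epsilon)^{-1}T-\frac m2T_0$ satisfies $T'\le1-\gamma$ for some $\gamma>0$. For normalized real $e$ one has $X(e)^2\le b^*(e)b(e)+h/2$. Hence $\langle X,T'X\rangle\le(1-\gamma)N+Ch$, and the claim follows in this case.

Suppose next that $\Phi$ is supported where $N\geq\rho$. We apply Lemma \ref{lem:semi} with
$$
\mathcal G=U(c)+2\gamma c(0)-\gamma\|\fP\|^2
$$
and $\gamma$ small. Its hypothesis holds by \eqref{eq:coerU}. It gives $\widehat H+\widehat U\ge\frac\gamma2N-o(1)$. Thus $\langle\Phi,(p^2+N+1)\Phi\rangle\lesssim\langle\Phi,(\widehat H+\widehat U)\Phi\rangle$, which is stronger than the claim.

In general we use a smooth partition $f_1(N)^2+f_2(N)^2=1$ subordinate to these two regions. A transition changes $N$ by $h$. By \eqref{eq:V1}, the IMS error of $\widehat H$ is therefore bounded by $Ch^2(\widehat H+C)$. The commutator of $f_j(N)$ with a field operator $X(f)$ has norm $O(h)\|f\|$. The same bound holds for the commutator with $\ell(X(\fP))$, because $\ell(t)-t\in C_c^\infty$. Hence
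$$
\langle f_j\Phi,\widehat Uf_j\Phi\rangle\lesssim\langle\Phi,(\widehat U+h^2)\Phi\rangle .
$$
Adding the bounds for the two pieces proves the lemma.
\end{proof}

\subsection{Localization of the center}

Put $\xi_z=\frac{2\alpha}m\nabla c(z)$, so that $\xi_0=\xi$. For fixed $M$ and a small fixed $\delta<\delta_0$ consider the events
$$
Z_z=\{|\xi_z|\le M,\ d_z\le\delta\}.
$$
Let $\zeta_z$ be a smooth function of $d_z$ that equals $1$ for $d_z\le\delta/2$ and $0$ for $d_z\ge\delta$.

We record some elementary geometry. Suppose that $d_z\le\delta$, and choose $z'$ with $d_{z'}\le d+h^{1/2}$. Then $|z-z'|\le3R$. Evaluating both distances at $y=z$ gives $|\cP(z-z')-\cP(0)|\le3\delta$. For small $\delta$, all such $z$ therefore lie in a small ball around $z'$ on which $\|\nabla^2c+m/2\|\le m/4$. On this ball $z\mapsto h^{1/2}\xi_z$ is bi-Lipschitz. On $Z_z$ we also have
$$
|z-z'|\lesssim|\nabla\cP(z-z')|\lesssim d+h^{1/2},
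$$
and thus $d_z\lesssim d+h^{1/2}$. This has three consequences.

\begin{itemize}
\item[(i)] $Z_z\cap Z_{z''}=\emptyset$ if $|z-z''|>Ch^{1/2}$. In particular, $\int\one_{Z_z}dz\lesssim h^{3/2}$.
\item[(ii)] There is a fixed $\delta'>0$ such that $d>\delta'$ on $Z_z\cap\{d_z\ge\delta/2\}$.
\item[(iii)] If $d\le\epsilon$ and $\epsilon$ is small, then $h^{-3/2}\int\one(|\xi_z|<1)\zeta_z^2\,dz=|B_1|+O(\epsilon)+o(1)$, where $B_1$ is the unit ball.
\end{itemize}
For (iii) one changes variables from $z$ to $\xi_z$, using that $\nabla^2c=-m/2+O(\epsilon+h^{1/2})$ at the relevant points.

By (i), locality and Schur's test, vectors $\Phi_z$ supported in $Z_z$ satisfy
\begin{equation}\label{eq:schur}
\en\Big(h^{-3/4}\int\Phi_z\,dz\Big)^2\lesssim\int\en(\Phi_z)^2\,dz .
\end{equation}
The same holds with $\|\cdot\|$ or $\|N_{>\Lambda}^{1/2}\cdot\|$ in place of $\en$. By (ii), \eqref{eq:ims} and Lemma \ref{lem:bad},
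\begin{equation}\label{eq:zeta}
\en(\zeta_z\Phi)\lesssim\en(\Phi)\qquad\text{if $\Phi$ is supported in }|\xi_z|\le M .
\end{equation}

Let $\tilde g$ be smooth, equal to $1$ on $|\xi|\le1$ and supported in $|\xi|\le2$. Put $\chi_z=h^{-3/4}\tilde g(\xi_z)\zeta_z$, and let $\tau_z=e^{-iz\cdot(p+P_f)}$ be the translations. For $\Psi\in\mathcal H$ define
\begin{equation}\label{eq:lift}
\Phi_z=W^*\tau_z^*\chi_z\Psi=\pP\otimes\Upsilon_z+\Phi_z^\perp .
\end{equation}

\begin{lemma}\label{lem:apriori}
We have $\int\|\Phi_z\|^2dz\lesssim\|\Psi\|^2$ and
$$
\int\big(\|N^{1/2}\Phi_z\|^2+\|\langle p\rangle\Phi_z^\perp\|^2\big)\,dz\lesssim\en(\Psi)^2 .
$$
\end{lemma}

\begin{proof}
By (i) and (ii), $\int\chi_z^2\,dz\lesssim1$ and
$$
\int\Gamma(\chi_z)\,dz\lesssim h+R^{-2}\one(d>\delta').
$$
Hence \eqref{eq:ims} and Lemma \ref{lem:bad} give $\int\en(\chi_z\Psi)^2dz\lesssim\en(\Psi)^2$. On the support of $\chi_0$ we have $U(c)\lesssim h$. Now apply Lemma \ref{lem:local} to each $\Phi_z$.
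\end{proof}

\section{Spectrum of the soft Hamiltonian}\label{sec:soft}

\subsection{The identification map}

For $a\in C_c^\infty(\R^3)$ and $\eta\in\F_\perp$ put
$$
w[a,\eta]=h^{-3/4}\zeta_0W(\pP\otimes a\otimes\eta).
$$
This vector has bounded support in $x$, so its fibers depend continuously on the total momentum. Fix a radial $g\in C_c^\infty(B_1)$ with $\int g=1$, and put $g_u=e^{iu\cdot\xi}g$. Define $\Theta(P):\F\to\F_\perp$ by
$$
\Theta(P)^*\eta=(2\pi)^{3/2}w[g_u,\eta](P).
$$
This map commutes with the orthogonal maps fixing $P$. For a wave packet $\int f(z)\tau_zw\,dz$, the fiber at $P'$ is $(2\pi)^{3/2}\widehat f(P')w(P')$. So the norm version of \eqref{eq:schur} gives $\|\Theta(P)\|\lesssim1$.

\begin{lemma}\label{lem:overlap}
For $a,a'\in C_c^\infty(\R^3)$ and $\eta,\eta'\in\F_\perp$,
\begin{equation}\label{eq:overlap}
\big\langle w[a,\eta](P),w[a',\eta'](P)\big\rangle=\overline{\widehat a(u)}\,\widehat{a'}(u)\,\langle\eta,\eta'\rangle+o(1),
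\end{equation}
uniformly for $a,a'$ in compact subsets of $C_c^\infty$. If $\eta$ is an eigenvector of $\B$, then $\Phi=\Theta(P)^*\eta$ satisfies $\|\Phi\|\to\|\eta\|$ and $\en(\Phi)\lesssim h^{1/2}$. Its component orthogonal to the soft subspace is $o(1)$.
\end{lemma}

\begin{proof}
By Sobolev's inequality, the squared $C^2$ norm of $c$ on $B(0,4R)$ has expectation $O(hR^3)$ in any fixed state with finite expected phonon number. So $d_0\to0$ in probability in the state $W(\pP\otimes a\otimes\eta)$. Therefore
\begin{equation}\label{eq:wclose}
h^{3/4}w[a,\eta]=W(\pP\otimes a\otimes\eta)+o(1).
\end{equation}

Write $w,w'$ for the two vectors. The left side of \eqref{eq:overlap} equals
$$
(2\pi)^{-3}\int e^{iP\cdot z}\langle w,\tau_zw'\rangle\,dz .
$$
Substitute $z=h^{1/2}y$. By (i), $y$ ranges over a bounded set. The operator $W^*\tau_zW$ is $\tau_z$ followed by the Weyl displacement by $\fP^z-\fP$. It converges strongly to the translation of $\xi$ by $y$. Dominated convergence gives \eqref{eq:overlap}. Since $(2\pi)^{3/2}\widehat{g_u}(u)=1$, it follows that $\|\Phi\|\to\|\eta\|$.

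Now let $w=w[g_u,\eta]$. The formula for $\widehat H$, together with \eqref{eq:known} and \eqref{eq:zeta}, gives $\en(h^{3/4}w)^2\lesssim h$. The product rule for $b$ gives $\|N_{>\Lambda}^{1/2}h^{3/4}w\|^2=o(h)$. Here we use that $\fP$ decays rapidly, and that the vectors $g_u\otimes\eta$ lie in a fixed compact subset of the form domain of $N/h$. By \eqref{eq:schur} for wave packets and by lower semicontinuity in the momentum, $\en(\Phi)^2\lesssim h$ and $\langle\Phi,N_{>\Lambda}\Phi\rangle=o(h)$. Thus a phonon with $|k|>\Lambda$ is present with probability $o(1)$. The event $|p|>\Lambda$ has probability $O(\Lambda^{-2})$.
\end{proof}

Let $K=\int_{|k|\le\Lambda}k\,b_k^*b_k\,dk$. The next lemma is the main step.

\begin{lemma}\label{lem:inter}
Let $\Psi,\Psi'\in\F$ satisfy $\|\Psi'\|\lesssim1$ and, in the fiber $P$,
\begin{gather}
\en(\Psi)\lesssim h^{1/2},\qquad\|(K-hP)\Psi\|=o(h^{1/2}),\label{eq:hyp1}\\
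|\langle\Phi,(H(P)-E_0)\Psi\rangle-h\langle\Phi,\Psi'\rangle|\le o(h^{1/2})\,\en(\Phi)\quad\text{for all }\Phi .\label{eq:hyp2}
\end{gather}
Then, with $\Theta=\Theta(P)$,
$$
\|\Theta\Psi\|=\|\Psi\|+o(1),\qquad\big\|(\B+1)^{-1}\big((\B+|u|^2/2m)\Theta\Psi-\Theta\Psi'\big)\big\|=o(1).
$$
\end{lemma}

\begin{proof}
At fixed $\alpha$, the hypotheses persist in nearby fibers. Replace $\Psi$ and $\Psi'$ by the vectors in $\mathcal H$ with fibers $f(P')\Psi$ and $f(P')\Psi'$, where $f$ is normalized and supported close to $P$. Then \eqref{eq:hyp1} and \eqref{eq:hyp2} hold on $\mathcal H$. With $\Upsilon_z$ from \eqref{eq:lift} put
$$
\theta_z=\int\overline{g_u(\xi)}\,\Upsilon_z(\xi)\,d\xi\in\F_\perp ,
$$
and define $\theta_z'$ in the same way from $\Psi'$. We have $\langle\eta,\theta_z\rangle=\langle\tau_zw[g_u,\eta],\Psi\rangle$. By Plancherel's theorem and continuity of the fibers of $w$, it suffices to prove the conclusions for $\theta,\theta'\in L^2(dz;\F_\perp)$ in place of $\Theta\Psi,\Theta\Psi'$. Afterwards we let $f$ concentrate at $P$.

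Let $n=N/h$, and let $n_\perp$ be its part in $\F_\perp$. Lemma \ref{lem:apriori} gives
\begin{equation}\label{eq:nb}
\int\|(n+1)^{1/2}\Phi_z\|^2dz\lesssim1,\qquad\int\|\langle p\rangle\Phi_z^\perp\|^2dz\lesssim h .
\end{equation}

\emph{Step 1: the dependence on $\xi$.} Take $\Upsilon_z'\in\F$ supported in $|\xi|\le1$, with $\int\|(n+1)^{1/2}\Upsilon_z'\|^2dz\le1$. Put $\Xi_z=\tau_zW(\pP\otimes\Upsilon_z')$. By locality, $\tilde g$ may be dropped from $\chi_z$ when we test against $\Xi_z$. Thus
$$
\int\langle\pP\otimes\Upsilon_z',W^*(K-hP)W\Phi_z\rangle\,dz=h^{-3/4}\int\langle\Xi_z,(K-hP)\zeta_z\Psi\rangle\,dz .
$$
Moving $\zeta_z$ to the left costs $O(h\Lambda)$, by the product rule for $b$ and (i). What remains is $o(h^{1/2})$, by \eqref{eq:hyp1} and the norm version of \eqref{eq:schur}.

On the other hand, the canonical commutation relations give $b(k\fP)+b^*(k\fP)=-ih^{1/2}\nabla_\xi$. Therefore
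$$
W^*KW=-ih^{1/2}\nabla_\xi+K-b(k\one_{|k|>\Lambda}\fP)-b^*(k\one_{|k|>\Lambda}\fP).
$$
By \eqref{eq:nb}, the last three terms contribute $O(h\Lambda)+o(h^{1/2})=o(h^{1/2})$. Hence
$$
\int\langle\Upsilon_z',(-i\nabla_\xi-u)\Upsilon_z\rangle\,dz=o(1),
$$
uniformly in $\Upsilon'$. This shows that $(n_\perp+1)^{-1/2}\nabla_\xi(e^{-iu\cdot\xi}\Upsilon_z)$ tends to zero in $L^2(dz;H^{-1}(B_1;\F_\perp))$.

We use the Ne\v cas inequality $\|v-\int gv\|_{L^2(B_1)}\lesssim\|\nabla v\|_{H^{-1}(B_1)}$; see \cite[Chapter I, \S2]{GR}. It extends to Hilbert space valued functions by expansion in a basis. Interpolating with the bound \eqref{eq:nb} on $(n_\perp+1)^{1/2}\Upsilon_z$, we find
\begin{equation}\label{eq:plane}
\int\big\|\Upsilon_z-e^{iu\cdot\xi}\theta_z\big\|^2_{L^2(B_1;\F_\perp)}\,dz=o(1).
\end{equation}
By (iii), Lemma \ref{lem:bad} and \eqref{eq:nb},
$$
\int\|\Upsilon_z\|^2_{L^2(B_1;\F_\perp)}\,dz=|B_1|\,\|\Psi\|^2+o(1).
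$$
Together with \eqref{eq:plane} this proves the first assertion.

\emph{Step 2: the equation.} Take $\eta_z\in\F_\perp$ with $\int\|(\B+1)\eta_z\|^2dz\le1$, and now put $\Upsilon_z'=g_u\otimes\eta_z$. The Bogoliubov transformation that diagonalizes $\B$ preserves the domain of $n_\perp$. Hence $\int\|(n+1)\Upsilon'_z\|^2dz\lesssim1$. Define
$$
L_z=\pP\otimes\Upsilon_z'+L_z^\perp,\qquad L_z^\perp=-\HP^{-1}qV\,\pP\otimes\Upsilon_z' .
$$
Since $V$ is a multiplication operator in the field, $L_z$ is supported in $|\xi|\le1$. By \eqref{eq:V2},
$$
\int\|\langle p\rangle(n+1)^{1/2}L_z^\perp\|^2\,dz\lesssim h .
$$
The choice of $L_z^\perp$ makes the cross terms cancel, so that
\begin{equation}\label{eq:fesh}
\langle L_z,\widehat H\Phi_z\rangle=\big\langle\Upsilon_z',(N-\langle X,TX\rangle)\Upsilon_z\big\rangle+\langle L_z^\perp,(N+V-\overline V)\Phi_z^\perp\rangle .
\end{equation}
By \eqref{eq:V2} and \eqref{eq:nb}, the integral of the last term is $O(h^{3/2})$. Using \eqref{eq:bog}, \eqref{eq:known} and \eqref{eq:plane}, we obtain
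\begin{equation}\label{eq:lhs}
\int\langle L_z,(\widehat H+\eP-E_0)\Phi_z\rangle\,dz=h\int\big\langle(\B+|u|^2/2m)\eta_z,\theta_z\big\rangle\,dz+o(h).
\end{equation}

We evaluate the left side in a second way. Put $\Xi_z=\tau_zWL_z$. Formula \eqref{eq:fesh}, with $L_z$ in place of $\Phi_z$, shows that $\int\en(\Xi_z)^2dz\lesssim h$. By locality, the left side of \eqref{eq:lhs} equals
$$
h^{-3/4}\int\langle\Xi_z,(H-E_0)\zeta_z\Psi\rangle\,dz .
$$
We move $\zeta_z$ to the left by \eqref{eq:comm}. By (ii), the error terms are supported in $Z_z\cap\{d>\delta'\}$. Apply Lemma \ref{lem:bad} to both $\Xi_z$ and $\Psi$, and use (i). The total error is at most
$$
C(R^{-1}+h)\Big(\int\en(\Xi_z)^2\,dz\Big)^{1/2}\en(\Psi)=o(h).
$$
The vector $\Phi=h^{-3/4}\int\zeta_z\Xi_z\,dz$ satisfies $\en(\Phi)\lesssim h^{1/2}$, by \eqref{eq:schur} and \eqref{eq:zeta}. So \eqref{eq:hyp2} shows that the left side of \eqref{eq:lhs} equals
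$$
h\langle\Phi,\Psi'\rangle+o(h)=h\int\langle\eta_z,\theta_z'\rangle\,dz+o(h).
$$
In the last step we dropped $L_z^\perp$, which contributes $O(h^{3/2})$. Comparing with \eqref{eq:lhs} and taking the supremum over $\eta_z$ proves the second assertion.
\end{proof}

\subsection{Proof of Proposition \ref{prop:soft}}

Let $\Psi$ be bounded and lie in a spectral subspace of $\widehat S=\widehat S(P)$ for a fixed bounded set. Then Lemma \ref{lem:inter} applies with $\Psi'=(\widehat S+|u|^2/2m)\Psi$. Indeed, $K-hP=-hp$ has norm at most $h\Lambda$ on the soft subspace, and \eqref{eq:hyp2} follows from Proposition \ref{prop:hard}. Hence
\begin{equation}\label{eq:final}
\|\Theta\Psi\|=\|\Psi\|+o(1),\qquad\|(\B+1)^{-1}(\B\Theta-\Theta\widehat S)\Psi\|=o(1),
\end{equation}
uniformly in such $\Psi$.

(a) Take $\Psi$ normalized and in the spectral subspace for $[s_\alpha-h,s_\alpha+h]$. By \eqref{eq:final}, $\|\Theta\Psi\|\to1$ and $(\B+1)^{-1}(\B-s_\alpha)\Theta\Psi\to0$. So $\dist(s_\alpha,\sigma(\B))\to0$. If $\Psi$ is odd under a reflection fixing $P$, then so is $\Theta\Psi$. States of $\B$ that contain only quanta of zero angular momentum are invariant under $O(3)$. Hence $\B\ge\omega_*$ on odd vectors, and the second claim follows.

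(b) By (a), $(\widehat S-\lambda)\Pi^0=o(1)$. By \eqref{eq:final}, $p_\lambda\Theta$ is asymptotically isometric on $\ran\Pi^0$. So the rank of $\Pi^0$ is at most $\dim\mathcal V_\lambda$ for large $\alpha$.

Conversely, let $\eta\in\mathcal V_\lambda$ be normalized, and let $\Phi_s$ be the soft component of $\Theta^*\eta$. By Lemma \ref{lem:overlap}, $\Phi_s=\Theta^*\eta+o(1)$ and $\|\Phi_s\|\to1$. Since $H^0$ commutes with the projection onto the soft subspace, also $\langle\Phi_s,\widehat S\Phi_s\rangle\lesssim1$. Therefore $\|\one(\widehat S>s)\Phi_s\|^2\lesssim s^{-1}$ for $s\ge1$. For fixed $s$ apply \eqref{eq:final} to
$$
\Psi=(\widehat S-\lambda)^{-1}(1-\Pi^0)\one(\widehat S\le s)\Phi_s ,
$$
and pair the result with $(\B+1)\eta$. Since $(\B-\lambda)\eta=0$, we get
$$
\|(1-\Pi^0)\one(\widehat S\le s)\Phi_s\|^2=\langle\eta,\Theta(\widehat S-\lambda)\Psi\rangle=o(1).
$$
As $s$ is arbitrary, $\Pi^0\Theta^*\eta=\Theta^*\eta+o(1)$. Thus $\Pi^0\Theta^*$ is asymptotically isometric on $\mathcal V_\lambda$, and by the rank bound it maps onto $\ran\Pi^0$. Let $I_0(P)$ be its unitary factor. It has the required properties, and
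\begin{equation}\label{eq:I0}
I_0(P)=\Theta(P)^*|_{\mathcal V_\lambda}+o(1).
\end{equation}

(c) We may assume $\|\eta\|=1$. Both vectors then have norm $\|\eta_0\|$, so it suffices to show that their inner product converges to $\|\eta_0\|^2$. Approximate $\eta_0$ in $L^2$ by $a\in C_c^\infty$. By \eqref{eq:wclose}, we may replace $\pP\otimes W(a\otimes\eta)$ by $\alpha^{-3/2}w[a,\eta]$. By \eqref{eq:I0} and \eqref{eq:overlap}, the inner product becomes
$$
\alpha^{-3}\int_{|P|\le A\alpha}\overline{\widehat{\eta_0}(u)}\,\big(\widehat a(u)+o(1)\big)\,dP=\langle\eta_0,a\rangle+o(1).
$$
Letting $a\to\eta_0$ completes the proof.\qed

\section{Proof of the selection rule}\label{sec:hvz}

We prove Proposition \ref{prop:hvz}. In this section $\alpha$ is fixed, and constants may depend on it.

Suppose that $E<E_{\rm odd}+h$ belongs to the essential spectrum of $H(P)$ on the pseudoscalar subspace. Choose orthonormal pseudoscalar vectors $\Psi_n\in\ran\one(|H(P)-E|\le1/n)$, and put $r_n=(H(P)-E)\Psi_n$. Then $\|N^{1/2}r_n\|\to0$, and $\|N^{1/2}\Psi_n\|$ is bounded.

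We first check a domain property. Put $w=\min\{N+1,j\}^{1/2}$. By the IMS formula and \eqref{eq:V1},
$$
\langle w\Psi_n,(H(P)-E)w\Psi_n\rangle=\re\langle w\Psi_n,wr_n\rangle+O(1),
$$
uniformly in $j$. So $N^{1/2}\Psi_n$ lies in the form domain of $H(P)$. Consequently $b_k\Psi_n$ lies in that form domain for almost every $k$.

The commutation relations, tested against finite-particle vectors with bounded momenta, give the pull-through formula
\begin{equation}\label{eq:pull}
\big(H(P-k)+h-E\big)b_k\Psi_n=-\frac h{|k|}\Psi_n+b_kr_n\qquad\text{for a.e. }k .
\end{equation}
Let $\varrho_k\in O(2)$ be the reflection in the plane containing $k$ and the third axis. It fixes both $k$ and $P-k$. After averaging over $O(2)$, we may assume that the wave functions of $\Psi_n$ and $r_n$ are pseudoscalar pointwise. Then $\Psi_n$, $b_k\Psi_n$ and $b_kr_n$ are all odd under $\varrho_k$. On such vectors $H(P-k)\ge E_{\rm odd}$. We can therefore solve \eqref{eq:pull}:
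$$
b_k\Psi_n=F(H(P-k))\Big(-\frac h{|k|}\Psi_n+b_kr_n\Big),\qquad F(t)=\frac1{\max\{t,E_{\rm odd}\}+h-E}.
$$

The term with $r_n$ tends to zero in $L^2(dk;\F)$. The operator $F(H(P-k))$ is norm continuous in $k$, and
$$
\int_{|k|>r}\|F(H(P-k))\Psi_n\|^2\frac{dk}{|k|^2}\lesssim\sup_{p\in\R^3}\int_{|k|>r}\frac{dk}{|k|^2\langle p-k\rangle^2}\lesssim\frac1r .
$$
Given $\epsilon>0$, we approximate $F(H(P-k))$ by a step function on $|k|\le r$, with $r$ large. This produces a finite-dimensional space $\mathfrak h\subset L^2(\R^3)$ such that, for large $n$, the function $k\mapsto b_k\Psi_n$ is within $\epsilon$ of $\mathfrak h\otimes\F$. Hence the expected number of phonons of $\Psi_n$ in $\mathfrak h^\perp$ is at most $\epsilon^2/h$.

The expected total number of phonons is bounded as well. So, for large $n$, the vectors $\Psi_n$ lie arbitrarily close to a fixed finite-dimensional subspace of $\F$. This contradicts their orthonormality.\qed

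\appendix

\section{A semiclassical lower bound}\label{app}

Let $\|c\|_x$ denote the $C^2$ norm of $c$ on $B(x,5R)\cup B(0,1)$.

\begin{lemma}\label{lem:semi}
Let $0\le\gamma<1$. Let $\mathcal G(x,c)$ be real and measurable, with $|\mathcal G(x,0)|\lesssim1$ and
$$
|\mathcal G(x,c)-\mathcal G(x,c')|\lesssim(1+\|c\|_x+\|c'\|_x)\|c-c'\|_x .
$$
Suppose that $p^2+V_\phi+(1-\gamma)\|\phi\|^2+\mathcal G(x,c_\phi)\ge e$ for all real $\phi$. Then
$$
H-\gamma N+\mathcal G(x,c)\ge e-o(1)(H-E_0+1).
$$
\end{lemma}

\begin{proof}
IMS localization in $x$ on the scale $R$ costs $O(R^{-2})$. We may therefore consider states supported in $|x-a|\le R$. Put
$$
f_y=e^{-ik\cdot y}|k|^{-1}\one(|k|\le R),\qquad B=B(a,6R)\cup B(0,1).
$$
Let $\Pi$ project onto the span of the real functions $f_y$ and $\partial_y^\beta\fP^y$ with $|\beta|\le4$, where $y$ runs through an $R^{-3}$-net of $B$. Its rank is $O(R^{12})$, and for all $y\in B$,
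$$
\|(1-\Pi)f_y\|\lesssim R^{-3/2},\qquad\|(1-\Pi)\partial_y^\beta\fP^y\|\lesssim R^{-3}.
$$
Choose a real orthonormal basis $e_j$ of $\ran\Pi$, and consider the random real function $\phi=\sum_jX(e_j)e_j$. Since $hR^{12}\to0$,
$$
\|\phi\|^2\le N+o(1).
$$

The difference $V-V_\phi$ has three parts. The part of $V$ with $|k|>R$ is $o(1)(p^2+N+1)$ by Lemma \ref{lem:V}. The operator $2X((1-\Pi)f_x)$ is $o(1)(N+1)$. Finally, the part of $V_\phi$ with $|k|>R$ has expectation at most $CR^{-1/2}\|\phi\|\|\psi\|\|\nabla\psi\|$ in an electron state $\psi$, because
$$
\Big|\int|\psi|^2e^{ik\cdot x}dx\Big|\le\frac{2\|\psi\|\|\nabla\psi\|}{|k|}.
$$

Next, $c(y)-c_\phi(y)=X((1-\Pi)\fP^y)$. By Sobolev's inequality,
$$
\|c-c_\phi\|_x^2\lesssim\sum_{|\beta|\le4}\int_BX\big((1-\Pi)\partial_y^\beta\fP^y\big)^2dy\lesssim R^{-3}(N+1).
$$
Since $\|c_\phi\|_x\lesssim\|\phi\|$, replacing $c$ by $c_\phi$ in $\mathcal G$ costs $o(1)(N+1)$.

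Up to an error $o(1)(p^2+N+1)$, the operator in the lemma is thus bounded below by $p^2+V_\phi+(1-\gamma)\|\phi\|^2+\mathcal G(x,c_\phi)$. The hypothesis applies to this operator for each fixed configuration of the field.
\end{proof}

\end{document}
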